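# Finiteness of 2-adic Galois representations unramified outside 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the finiteness conjecture of Fontaine and Mazur for 2-adic representations of $\operatorname{Gal}(\bar{\mathbb Q}/\mathbb Q)$ which are unramified outside 2 and have dimension at most 4. Nothing is assumed about self-duality, regularity of the weights, the residual representation or the field of coefficients. The main step describes leading terms of elements of ramification subgroups through the $p$-curvature of an explicit connection in characteristic 2. As an application, representations of dimension at most 4 over complete local rings of residue characteristic 2, unramified outside 2 and with ramification of bounded depth at 2, have finite image.

## 0. Introduction

Let $G_{\mathbb Q}$ be the absolute Galois group of $\mathbb Q$ and let $G=\operatorname{Gal}(\bar{\mathbb Q}_2/\mathbb Q_2)\subset G_{\mathbb Q}$. Fix a finite extension $K$ of $\mathbb Q_2$ and integers $h_1\le h_2$. Denote by $\operatorname{Geom}(K,h_1,h_2)$ the set of isomorphism classes of continuous irreducible representations
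$$\rho:G_{\mathbb Q}\longrightarrow \operatorname{GL}_n(\bar{\mathbb Q}_2),\qquad n\ge1,$$
which are unramified at all odd primes and whose restriction to $G_K$ is semistable with Hodge–Tate weights in $[h_1,h_2]$.

### 0.1. Motivation

Fontaine and Mazur conjectured [FM, Conjecture 2a] that there are only finitely many irreducible geometric representations over $\bar{\mathbb Q}_p$ with given dimension, set of ramified primes, inertial level and Hodge–Tate weights. For $p=2$ and the ramification set $\{2\}$, this says that $\operatorname{Geom}(K,h_1,h_2)$ has finitely many elements of each dimension.

In dimension 1 this is class field theory. For odd representations of dimension 2 with distinct weights it follows from modularity; the residually reducible case at $p=2$ is covered by the recent preprint [OA]. The finiteness theorems known to us in higher dimension come from automorphy lifting, cf. e.g. [Th], and put conditions both on the weights and on the residual representation. They do not apply here, because in dimension $\le4$ the residual representation turns out to be unipotent. Moreover, our representations need not be self-dual, as the three-dimensional example of van Geemen and Top [GT] shows.

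There is another approach, due to Fontaine [Fo1, Fo3] and Abrashkin [Ab1], which compares ramification estimates with lower bounds for discriminants. It needs no automorphic input, but it works only for very small weights and level.

We also start from a ramification estimate, but its size will be irrelevant. The idea is as follows. Consider the $\mathbb F_2$-algebra spanned by a finite totally ramified 2-quotient of $G$. Its $(\varphi,\Gamma)$-module provides a filtration whose graded algebra has two generators $x,y$, with $x^2=0$. If the quotient kills the ramification subgroup $G^v$, then the connection
$$\frac{d}{dw}+x+yw$$
has nilpotent $p$-curvature, with an exponent depending only on $v$. This forces $x$ and $y$ to generate a nilpotent algebra in every representation where $x$ has rank $\le2$.

### 0.2. The main statement

**Theorem.** *For all $K,h_1,h_2$, the set $\operatorname{Geom}(K,h_1,h_2)$ contains*

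a) *only finitely many representations of dimension $\le4$;*

b) *only finitely many representations of dimension 5 with reducible reduction;*

c) *only finitely many representations, of all dimensions together, whose image is a pro-2 group and for which one of the two eigenspaces of complex conjugation has dimension $\le2$.*

Part a) is the full conjecture for $p=2$, the ramification set $\{2\}$ and dimension $\le4$. We do not prove the conjecture in arbitrary dimension; Remark 3.2.2 shows where the argument stops.

In Section 1 we construct the filtration and the elements $x,y$. We use Fontaine's $(\varphi,\Gamma)$-modules [Fo2] and the normal form from Abrashkin's nilpotent Artin–Schreier theory [Ab2]. Section 2 contains the Main Lemma on $p$-curvature. A relation between ramification and connections on $\varphi$-modules was found earlier, in nilpotent class $<p$, in [Ab5]. In Section 3 we deduce a local finiteness theorem.

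Section 4 provides the ramification estimate. In Section 5 we show, by the discriminant method of Tate [Ta] and Moon [Mo], that in dimension $\le4$ the image is automatically a pro-2 group. The Theorem is proved in Section 6, and Section 7 gives applications.

### 0.3. Relation to ramification of bounded depth

Boston [Bo] extended the unramified Fontaine–Mazur conjecture to representations over arbitrary complete Noetherian local rings; cf. [AC] and [Lu] for results obtained by automorphic methods. Hajir and Maire [HM] extended it in another direction, to wild ramification of bounded depth. For $p$-adic Lie groups, bounded depth implies finite inertia by Sen's theorem [Se], but that theorem says nothing about coefficients such as $\mathbb F_p[[t]]$. Theorem A in Section 7 allows both extensions at once, for $p=2$, the ramification set $\{2\}$ and dimension $\le4$.

*Basic notation.*

- $G^v$ are the ramification subgroups in the upper numbering, normalised so that $G^0$ is the inertia subgroup.
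- $Q_\infty$ is the extension of $\mathbb Q_2$ generated by all $\zeta+\zeta^{-1}$, $\zeta\in\mu_{2^\infty}$. We set $H=G_{Q_\infty}$ and $\Gamma=G/H=\mathbb Z_2^\times/\{\pm1\}$.
- $\gamma\in G$ is an element on which the cyclotomic character equals 3. Its image generates $\Gamma\simeq\mathbb Z_2$ topologically. The cyclotomic character has Hodge–Tate weight 1.
- $\operatorname{St}_m(z_1,\dots,z_m)=\sum_\sigma\operatorname{sgn}(\sigma)z_{\sigma(1)}\cdots z_{\sigma(m)}$. By the Amitsur–Levitzki theorem, $\operatorname{St}_{2d}$ vanishes identically on $n\times n$ matrices over a non-zero commutative ring if and only if $n\le d$.

## 1. A filtration attached to a $(\varphi,\Gamma)$-module

In Sections 1 and 2, $B$ is a non-zero finite associative $\mathbb F_2$-algebra and $\rho:G\to B^\times$ is a continuous homomorphism such that
$$\rho(G)\text{ is a 2-group and }\rho(G^0)\text{ spans }B.\tag{1.0}$$
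Thus $B$ is local with residue field $\mathbb F_2$. Its radical $I$ is nilpotent, and $\rho(G)\subset1+I$.

### 1.1. The field of norms

The field of norms [Wi] of $\mathbb Q_2(\mu_{2^\infty})$ is $\mathbb F_2((X))$, where $a\in\mathbb Z_2^\times$ acts by $1+X\mapsto(1+X)^a$. Taking invariants of $-1$, we see that the field of norms of $Q_\infty$ is
$$E=\mathbb F_2((Y)),\qquad Y=(1+X)+(1+X)^{-1},$$
and that $\gamma(Y)=Y+Y^3$. For $w=Y^{-1}$ this gives
$$\gamma(w^j)=w^j(1+w^{-2})^{-j}=w^j+jw^{j-2}+\cdots.\tag{1.1.1}$$

The group $G$ acts on $E^{\rm sep}$, and $H=\operatorname{Gal}(E^{\rm sep}/E)$. Let $\operatorname{val}$ be the valuation with $\operatorname{val}(w)=-1$. Let $E'$ be the fixed field of $H\cap\operatorname{Ker}\rho$. We let $G$ and the Frobenius $\varphi:f\mapsto f^2$ act on $B\otimes E'$ through the second factor.

If $E_0$ is the $\mathbb F_2$-span of 1 and all $w^m$ with $m>0$ odd, then $E=E_0\oplus(\varphi-1)E$.

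### 1.2. The elements $A$ and $C$

**Proposition 1.2.1.** *There is $U\in1+I\otimes E'$ such that $h(U)=U\rho(h)$ for all $h\in H$, and*
$$A:=\varphi(U)U^{-1}\in1+I\otimes E_0.$$

*Proof.* Apply the additive Hilbert 90 to the quotients $(I^j/I^{j+1})\otimes E'$. This gives $U$ with the first property. Then $A$ is $H$-invariant, so $A\in1+I\otimes E$.

Replacing $U$ by $(1+Z)U$, with $Z\in I^j\otimes E$, changes $A$ by $(\varphi-1)Z$ modulo $I^{j+1}\otimes E$. Induction on $j$ gives the second property. $\square$

For $g\in G$ set $C_g=g(U)\rho(g)^{-1}U^{-1}$. This element is $H$-invariant, so it lies in $1+I\otimes E$. It depends only on the image of $g$ in $\Gamma$, and direct substitution gives
$$C_{g_1g_2}=g_1(C_{g_2})C_{g_1},\qquad g(A)C_g=\varphi(C_g)A.\tag{1.2.2}$$
Write
$$A=1+a_0+\sum_{m>0\text{ odd}}a_mw^m,\qquad C:=C_\gamma=1+\sum_{j\in\mathbb Z}c_jw^j.$$
All $a_m,c_j$ belong to $I$, and they vanish for large positive indices.

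**Proposition 1.2.3.** a) $c_{-1}\equiv a_1\bmod I^2$;

b) $I=\mathbb F_2a_1+\mathbb F_2c_0+I^2$.

*Proof.* a) Modulo $I^2$, (1.2.2) becomes $(\gamma-1)A\equiv(\varphi-1)C$. By (1.1.1) the left side contains only odd powers of $w$. Hence $c_j\equiv c_{2j}$ for all $j$, and so $c_j\equiv0$ for $j>0$.

The left side therefore contains no positive powers of $w$. Looking at its highest term gives $a_m\equiv0$ for $m\ge3$. Now compare the coefficients of $w^{-1}$.

b) Otherwise $B$ has a quotient $\mathbb F_2[\varepsilon]$, $\varepsilon^2=0$, in which $a_1=c_0=0$. In this quotient $A=1+a_0$. Thus $\varphi(C)=C$, so $C=1+c_0=1$, and $C_g=1$ for all $g$.

Also $U=1+\varepsilon u$ with $u^2+u\in\mathbb F_2$. So $\rho(g)=U^{-1}g(U)$ is trivial on $G^0$ in this quotient, which contradicts (1.0). $\square$

### 1.3. The filtration

We allow three kinds of factors:

- an arbitrary element of $I$, with weight 1;
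- $a_m$ for odd $m$, with weight $m$;
- $c_j$ for $j\ge0$, with weight $2j+2$.

**Definition.** $B_0=B$, and for $r\ge1$, $B_r$ is the span of all products of such factors of total weight $\ge r$.

Then $B_1=I$, $B_rB_{r'}\subset B_{r+r'}$, and $B_r=0$ for large $r$. Let $\operatorname{gr}B=\bigoplus B_r/B_{r+1}$. Let $\bar a_m$ and $\bar c_j$ ($j\ge0$) be the classes of $a_m$ and $c_j$ in degrees $m$ and $2j+2$. Set
$$x=\bar a_1,\qquad y=\bar c_0.$$
By Proposition 1.2.3, $B_1/B_2=\mathbb F_2x$, and the class of $c_{-1}$ in degree 1 is $x$. So $\operatorname{gr}B$ is generated by the $\bar a_m$ and $\bar c_j$.

Choose a basis $b_i$ of $B$ adapted to the filtration, with $b_i$ of degree $r_i$. For $\lambda=1,2$ and $Z=\sum b_i\otimes f_i\in B\otimes E'$ put
$$\nu_\lambda(Z)=\min_i\bigl(r_i+\lambda\operatorname{val}f_i\bigr).$$
These functions are $G$-invariant, and
$$\nu_\lambda(ZZ')\ge\nu_\lambda(Z)+\nu_\lambda(Z'),\qquad\nu_1(\varphi Z)=\nu_2(Z),\qquad2\nu_1(Z)\ge\nu_2(Z).\tag{1.3.1}$$
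The graded ring of $B\otimes E$ with respect to $\nu_1$ is $(\operatorname{gr}B)[w,w^{-1}]$, where $w$ has degree $-1$. If $\nu_1(Z)\ge r$, we call the class of $Z$ in degree $r$ its *symbol of degree $r$*.

### 1.4. The connection

The definition of the weights and (1.1.1) give the following.

- $\nu_1(A)\ge0$, with symbol $\bar A=1+P$, where $P=\sum_{m\text{ odd}}\bar a_mw^m$.
- $\nu_1(\gamma A-A)\ge2$, with symbol $w^{-2}P$.
- $\nu_1(C-1)\ge2$, with symbol $y+xw^{-1}$. Indeed, $\nu_1(c_jw^j)\ge j+2$ for $j\ge0$, and $\nu_1(c_jw^j)\ge1-j$ for $j<0$.
- $\nu_1(\varphi C-1)\ge2$, with symbol $\beta:=\sum_{j\ge0}\bar c_jw^{2j}$.

Since $P$ is nilpotent, $\bar A$ is invertible in $(\operatorname{gr}B)[w]$. Let $\partial=d/dw$.

**Proposition 1.4.1.** *The algebra $\operatorname{gr}B$ is generated by $x$ and $y$, and $x^2=0$. As operators on $(\operatorname{gr}B)[w]$,*
$$(\partial+w\beta)\circ\bar A=\bar A\circ(\partial+x+yw).\tag{1.4.2}$$

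*Proof.* By (1.2.2),
$$(\gamma A-A)C+A(C-1)=(\varphi C-1)A.$$
Take symbols of degree 2 and multiply by $w$:
$$w^{-1}P+(1+P)(x+yw)=w\beta(1+P).$$
This is (1.4.2), because the derivative of $\bar A$ is $w^{-1}P$. The polynomial $P$ is odd and $\beta$ is even, so separating odd and even powers gives
$$\beta=y+w^{-1}Px,\qquad P=xw+w^2(Py+\beta P).$$
These relations express all coefficients of $P$ and $\beta$ recursively through $x$ and $y$. The constant term of the first relation reads $y=y+x^2$. $\square$

## 2. Ramification and $p$-curvature

Suppose now that $\rho(G^v)=1$ for an integer $v\ge2$, and put $N=2^v$.

### 2.1. The action of ramification subgroups on $E'$

**Lemma 2.1.1.** *There is $g\in\operatorname{Ker}\rho$ with the same image in $\Gamma$ as $\gamma^N$, such that*
$$\operatorname{val}(gf-f)\ge\operatorname{val}f+3N/2\qquad\text{for all }f\in E'.$$

*Proof.* For $s>1$ we have $(\Gamma:\Gamma^s)=2^{\lceil s\rceil-2}$. So we can choose $g\in G^{v+2}$ with the required image.

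Let $\mathcal G=G/(H\cap\operatorname{Ker}\rho)$. It is the Galois group of an arithmetically profinite extension with field of norms $E'$. The kernel of the surjection $\mathcal G^0\to\Gamma$ has order $e$, the ramification index of $E'/E$.

For $s\ge v$ the map $\mathcal G^s\to\Gamma^s$ is bijective, because $\rho(G^s)=1$. Thus the inverse Herbrand function of $\mathcal G$ satisfies
$$\psi(v+2)\ge\int_v^{v+2}(\mathcal G^0:\mathcal G^s)\,ds=e(2^{v-1}+2^v)=3eN/2.$$
By [Wi, Corollaire 3.3.4], the lower ramification filtration of $\mathcal G$ coincides with its filtration as a group of automorphisms of $E'$. So $g$ is trivial on the residue field of $E'$, and $e\operatorname{val}(g\pi/\pi-1)\ge\psi(v+2)$ for a uniformiser $\pi$ of $E'$. The inequality for all $f$ follows. $\square$

### 2.2. The Main Lemma

Since $x^2=0$ and $\partial^2=0$, the $p$-curvature $(\partial+x+yw)^2$ is multiplication by
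$$\Psi(w)=y+(xy+yx)w+y^2w^2.$$

**Main Lemma.** $\Psi(w)^N=0$ *in* $(\operatorname{gr}B)[w]$.

*Proof.* Take $g$ from Lemma 2.1.1. We estimate $\varphi(C_g)-1$ in two ways.

*Step 1.* From $\varphi U=AU$ and (1.3.1),
$$\nu_2(U)=\nu_1(AU)\ge\nu_1(U)\ge\nu_2(U)/2.$$
So $\nu_2(U)\ge0$. Then also $\nu_2(U^{-1})\ge0$, because $U^{-1}=\sum_i(1-U)^i$.

Lemma 2.1.1 gives $\nu_2(gU-U)\ge3N$. Since $\rho(g)=1$, we have $C_g-1=(gU-U)U^{-1}$. Therefore
$$\nu_1(\varphi C_g-1)=\nu_2(C_g-1)\ge3N.\tag{2.2.1}$$

*Step 2.* Consider the additive operator $T(Z)=\gamma(Z)\varphi(C)$ on $B\otimes\varphi(E)$. By (1.2.2), $T^N(1)=\varphi(C_{\gamma^N})=\varphi(C_g)$. As $N$ is a power of 2,
$$\varphi(C_g)-1=(T-1)^N(1).$$
On $B\otimes\varphi(E)$ the operator $\gamma-1$ increases $\nu_1$ by at least 4, since $\gamma(w^2)=w^2(1+w^{-4})^{-1}$. The formula
$$(T-1)Z=(\gamma Z-Z)\varphi(C)+Z(\varphi C-1)$$
shows that $T-1$ increases $\nu_1$ by at least 2 and acts on symbols as right multiplication by $\beta$. So the symbol of degree $2N$ of $\varphi(C_g)-1$ is $\beta^N$. By (2.2.1), $\beta^N=0$.

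*Step 3.* As $\beta$ is even, $(\partial+w\beta)^2=\beta+w^2\beta^2$. By (1.4.2), $\Psi=\bar A^{-1}(\beta+w^2\beta^2)\bar A$, and the $N$-th power of this is zero. $\square$

## 3. Pairs of operators with nilpotent $p$-curvature

Let $k$ be an uncountable algebraically closed field of characteristic 2. In 3.1 and 3.2, $x$ and $y$ are endomorphisms of a finite-dimensional $k$-space $V$ such that $x^2=0$ and $\Psi(w)$ is nilpotent. In particular, $y=\Psi(0)$ is nilpotent.

### 3.1. A determinant identity

Let $W=xV$ and consider the polynomial
$$m(a)=x(1+ay)^{-1}\big|_W=\sum_{j\ge0}a^j\,xy^j\big|_W\in\operatorname{End}(W)[a].$$

**Proposition 3.1.1.** $\det_W\bigl(1+(a+b)m(a)m(b)\bigr)=1$ *in* $k[a,b]$.

*Proof.* Put $\tau=w^2$. The operator $D=\partial+x+yw$ on $V[w]$ is $k[\tau]$-linear, and it is nilpotent since $D^2=\Psi$. In the basis $1,w$ of $k[w]$ over $k[\tau]$,
$$\partial=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad w=\begin{pmatrix}0&\tau\\1&0\end{pmatrix}.$$

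It suffices to treat distinct $a,b\in k$. Choose $\mu$ with $\mu^2=a+b$, and specialise $\tau$ to $ab/(a+b)$. Let $M=(\mu^{-1}+\partial)^{-1}=\mu+\mu^2\partial$. Both $D$ and $\partial$ are nilpotent, so the operator
$$M(\mu^{-1}+D)=1+y\otimes Mw+x\otimes M$$
on $V\otimes k^2$ has determinant 1. Here
$$M=\begin{pmatrix}\mu&\mu^2\\0&\mu\end{pmatrix},\qquad Mw=\begin{pmatrix}\mu^2&\mu\tau\\ \mu&0\end{pmatrix}.$$
The vectors $e_a=(a,\mu)^t$ and $e_b=(b,\mu)^t$ form a basis of $k^2$, and
$$Mw\,e_a=ae_a,\quad Mw\,e_b=be_b,\quad Me_a=\mu e_b,\quad Me_b=\mu e_a.$$
Therefore
$$\det\begin{pmatrix}1+ay&\mu x\\ \mu x&1+by\end{pmatrix}=1.$$
The diagonal blocks are unipotent, so
$$\det\nolimits_V\bigl(1+\mu^2x(1+ay)^{-1}x(1+by)^{-1}\bigr)=1.$$
This operator induces the identity on $V/W$, so its determinant can be computed on $W$. $\square$

### 3.2. The case of rank $\le2$

**Proposition 3.2.1.** *If $\dim W\le2$, then all sufficiently long words in $x$ and $y$ vanish.*

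*Proof.* We show that $m(a)m(b)=0$ for all $a,b$. This means that $xy^ixy^jx=0$ for all $i,j\ge0$, which suffices since $y$ is nilpotent.

For $\dim W\le1$ the claim is immediate from Proposition 3.1.1. For $\dim W=2$, put $\delta=\det m$. Then that proposition says
$$\operatorname{tr}\bigl(m(a)m(b)\bigr)=(a+b)\delta(a)\delta(b).$$
Setting $b=a$ gives $(\operatorname{tr}m)^2=\operatorname{tr}(m^2)=0$. So $m=\begin{pmatrix}h&e\\f&h\end{pmatrix}$ and $\delta=h^2+ef$, and the identity becomes
$$e(a)f(b)+f(a)e(b)=(a+b)\delta(a)\delta(b).$$
Differentiate in $b$ and then put $b=a$. We obtain $\delta'=(ef)'=\delta^2$. Comparing degrees gives $\delta=0$.

So all values of $m$ are nilpotent, and $\operatorname{tr}(m(a)m(b))=0$. If some value is non-zero, choose the basis of $W$ in which it equals $\begin{pmatrix}0&1\\0&0\end{pmatrix}$. Then $f=0$, and hence $h=0$. The claim follows. $\square$

**Remark 3.2.2.** The determinant identity alone does not suffice when $\dim W=4$. Let $\langle\ ,\ \rangle$ be the determinant form on $k^2$, let $p(a)=(1,a)$, and define $m(a)$ on $k^2\otimes k^2$ by
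$$m(a)(u\otimes u')=a\langle u,p(a)\rangle\,u'\otimes p(a).$$
Then $m(a)m(b)m(a)=0$, so the identity holds. But for distinct non-zero $a,b,c$, the operator $m(a)m(b)m(c)$ has a non-zero eigenvalue on $p(b)\otimes p(a)$.

### 3.3. The local finiteness theorem

**Theorem 3.3.1.** *For every integer $v\ge2$ there is a constant $d(v)$ with the following property. Suppose $(B,\rho)$ satisfies (1.0), $\rho(G^v)=1$, and one of the following holds:*

(i) $\operatorname{St}_{10}$ *vanishes identically on $B$;*

(ii) *there is $\xi\in I$ such that $\rho(H)\subset1+B\xi B$ and $\operatorname{St}_4(\xi z_1,\dots,\xi z_4)\xi=0$ for all $z_i\in B$.*

*Then $\dim_{\mathbb F_2}B\le d(v)$.*

*Proof.* The identities are multilinear in the $z_i$, so they pass to $\operatorname{gr}B$. In case (ii) we obtain
$$\operatorname{St}_4(xz_1,\dots,xz_4)x=0.\tag{3.3.2}$$
Indeed, if $\xi\notin B_2$, its class in $B_1/B_2$ is $x$. If $\xi\in B_2$, then $U$ is $H$-invariant modulo $B_2$, and $A-1\equiv(\varphi-1)(U-1)$ modulo $B_2$. As $E_0\cap(\varphi-1)E=0$, this forces $x=0$, and (3.3.2) is trivial.

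Let $\mathcal A$ be the $k$-algebra with generators $x,y$ of degrees $1,2$ and the following relations:

- $x^2=0$;
- all coefficients of $\Psi(w)^N$ vanish, where $N=2^v$;
- the identity $\operatorname{St}_{10}=0$ in case (i), or (3.3.2) in case (ii).

This algebra is graded, and $y^N=0$ in it. By Proposition 1.4.1 and the Main Lemma it maps onto $(\operatorname{gr}B)\otimes k$. So it suffices to prove that $\dim_k\mathcal A<\infty$.

Let $V$ be a simple $\mathcal A$-module. Since $k$ is uncountable and $\dim_k\mathcal A$ is at most countable, $\operatorname{End}_{\mathcal A}V=k$. So Jacobson's density theorem applies over $k$.

In case (i), if $\dim V\ge6$, then $M_6(k)$ is a subquotient of $\mathcal A$, which is impossible. So $\dim V\le5$, and $x^2=0$ gives $\dim xV\le2$.

In case (ii), suppose $xV$ contains a subspace of dimension 3. By density, each endomorphism of this subspace is induced by some $xz$ with $z\in\mathcal A$. Then (3.3.2) makes $\operatorname{St}_4$ vanish on $M_3(k)$, which is impossible. So $\dim xV\le2$ again. Moreover $V$ is finite-dimensional: either $V=k[y]xV$, or $x=0$ and $\dim V=1$.

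By Proposition 3.2.1, $x$ and $y$ act as zero on every simple module. Thus each homogeneous $z$ of positive degree lies in the Jacobson radical. Then $1-z$ is invertible in the graded algebra $\mathcal A$, so $z$ is nilpotent.

Consider the subalgebra without unit generated by $xy^j$, $0\le j<N$. It satisfies the identity $\operatorname{St}_{10}=0$ or $\operatorname{St}_4(z_1,\dots,z_4)z_5=0$, and all words in its generators are nilpotent. By Shirshov's theorem [Sh], a finitely generated algebra with these two properties is nilpotent. So words with sufficiently many letters $x$ vanish in $\mathcal A$. Since $y^N=0$, only finitely many words are non-zero. $\square$

## 4. Ramification of semistable representations modulo 2

We need only the existence of a bound. Explicit bounds for odd $p$ are in [CL]; we give a proof which works for $p=2$. The passage between $G_K$ and equations in characteristic $p$ through the Kummer tower is the technique of [Ab4, 8.3] and [CL]. Sharper estimates for such equations are in [Ab3].

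**Proposition 4.1.** *For a finite extension $K/\mathbb Q_2$ and $h\ge1$ there is an integer $v=v(K,h)\ge2$ with the following property. The group $G^v$ is contained in $G_K$ and acts trivially on $T/2T$, for every $G_K$-stable lattice $T$ in a semistable representation with Hodge–Tate weights in $[0,h]$.*

*Proof.* Let $K_\pi$ be generated over $K$ by a compatible system of $2^n$-th roots of a uniformiser. Its field of norms is $F_0=\kappa((u))$, where $\kappa$ is the residue field of $K$. Put $c=he(K/\mathbb Q_2)$.

By [Ki, Proposition 2.1.5 and Lemma 2.1.15], the restriction of $T$ to $G_{K_\pi}=G_{F_0}$ comes from a free Breuil–Kisin module of height $\le h$. Hence $T/2T$ is the $G_{F_0}$-module of solutions in $F_0^{\rm sep}$ of
$$Z^{(2)}=ZM.\tag{4.2}$$
Here $Z$ is a row vector, $Z^{(2)}$ is obtained by squaring its coordinates, and both $M$ and $u^cM^{-1}$ have entries in $\kappa[[u]]$. Let $F$ be the field generated by all solutions.

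**Lemma 4.3.** *The group $G_{F_0}^{2c+1}$ acts trivially on $F$.*

*Proof of lemma.* By Fontaine's criterion [Fo1, Proposition 1.5], it suffices to prove the following. If $F'/F_0$ is finite and there is a $\kappa[[u]]$-algebra map $\eta:O_F\to O_{F'}/u^{2c+1}$, then $F$ embeds into $F'$.

All solutions of (4.2) are integral. A non-zero solution has a coordinate dividing $u^c$, because $Z=Z^{(2)}M^{-1}$.

Given a solution $Z$, lift $\eta(Z)$ to a vector $Z_0$ over $O_{F'}$. The map
$$Z_1\mapsto\bigl(Z_1^{(2)}+Z_0^{(2)}-Z_0M\bigr)M^{-1}$$
is a contraction on the set of vectors divisible by $u^{c+1}$. So there is a unique solution over $F'$ congruent to $Z_0$ modulo $u^{c+1}$.

By uniqueness, this solution depends additively on $Z$. It is non-zero if $Z\ne0$, since then a coordinate of $Z_0$ divides $u^c$. Counting solutions shows that all of them are defined over $F'$. $\square$

By [Wi, Corollaire 3.3.6], the ramification subgroups of $G_{F_0}$ are the intersections of $G_{K_\pi}$ with those of $G$, up to a change of index. So there is $v_1$, depending only on $K$ and $h$, such that $G^{v_1}\subset G_K$ and $G_{K_\pi}\cap G^{v_1}$ acts trivially on $T/2T$. Let $\mathcal N\subset G^{v_1}$ be the closed normal subgroup of $G_K$ generated by $G_{K_\pi}\cap G^{v_1}$. It remains to show that $G^v\subset\mathcal N$ for large $v$.

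The group $\Delta=\operatorname{Gal}(K_\pi(\mu_{2^\infty})/K)$ is open in $\mathbb Z_2\rtimes\mathbb Z_2^\times$, and $G_{K_\pi}$ is the preimage of $\{0\}\rtimes\mathbb Z_2^\times$. Up to finite groups, the abelianisation of $\Delta$ is the cyclotomic quotient, so the inertia subgroup of $\Delta$ is open. By Sen's theorem [Se], ramification subgroups of a totally ramified $p$-adic Lie extension are open. Thus $G^{v_1}$ has open image in $\Delta$.

The image of $\mathcal N$ is therefore a normal subgroup of $\Delta$ containing an open subgroup of $\{0\}\rtimes\mathbb Z_2^\times$. Taking commutators shows that it is open. So it contains the image of $G^v$ for some $v\ge v_1$.

For $g\in G^v$, choose $g'\in\mathcal N$ with the same image in $\Delta$. Then $gg'^{-1}\in G_{K_\pi}\cap G^{v_1}\subset\mathcal N$. $\square$

## 5. Representations modulo 2 of dimension $\le4$

### 5.1. The local estimate

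For a finite extension $F$ of $\mathbb Q_2^{\rm nr}$ of degree $e_F$, the Herbrand function $\phi_F$ of $F/\mathbb Q_2^{\rm nr}$ is concave and equals $d_F+t/e_F$ for large $t$. So $\phi_F(t)\le d_F+t/e_F$ for all $t\ge0$. If $F$ is tame, then $d_F=0$.

Let $F'=F(\sqrt f)$ be a quadratic extension with ramification break $b$. Then $b\le2e_F$, with equality if and only if $f$ has odd valuation. We have
$$d_{F'}=d_F+b/(2e_F)\le d_F+1.$$
If $G^v$ fixes $F$ and $v>d_F+b/e_F$, then $G^v$ fixes $F'$. In particular:

**(5.1.1)** *For $v>3$, the group $G^v$ fixes every field obtained from a tame extension by at most two successive quadratic extensions.*

**Proposition 5.1.2.** *If $n\le4$ and $v>13/4$, every continuous $\bar\rho:G\to\operatorname{GL}_n(\bar{\mathbb F}_2)$ is trivial on $G^v$.*

*Proof.* There are two cases.

1) $\bar\rho$ has at most three composition factors. Let $P$ be the wild inertia group. It acts trivially on each factor.

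2) $\bar\rho$ has four composition factors. They are characters of odd order, hence unramified. Let $P$ be the maximal pro-2 quotient of $G^0$.

In both cases $P$ is a free pro-2 group. Replace it by a free quotient of finite rank through which $\bar\rho$ factors, with basis $t_0,t_1,\dots$. Then $\mathbb F_2[[P]]$ is the algebra of non-commutative power series in the $t_i-1$; let $J$ be its augmentation ideal. The coefficient of a word of length $l$ is the corner entry of a homomorphism from $P$ to the unitriangular group $U_{l+1}(\mathbb F_2)$.

Let $g\in P$ come from $G^v$. The group $U_3(\mathbb F_2)$ is a 2-group acting faithfully on four points. So (5.1.1) gives $g-1\in J^3$. This settles case 1), where $J^3$ acts as zero.

In case 2) we must show that $g-1\in J^4$. Unit classes have index 2 among the square classes of $F_0=\mathbb Q_2^{\rm nr}$. So we can choose the basis in such a way that, for $i\ne0$, the character dual to $t_i$ corresponds to the square root of a unit. Let $c_{pqr}$ be the coefficient of $(t_p-1)(t_q-1)(t_r-1)$ in $g$.

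Suppose $c_{pqr}\ne0$ with $r\ne0$. The corresponding map $P\to U_4(\mathbb F_2)$ gives an affine action on $\mathbb F_2^3$ in which $g$ is a non-zero translation. Consider the stabilisers of the last one, two and three coordinates of the origin. They define fields $F_1\subset F_2\subset F_3$ over $F_0$, and $g$ does not fix $F_3$. By (5.1.1) all three steps are quadratic.

Since $r\ne0$, the first step has break 1. So $d_{F_1}=1/2$ and $d_{F_2}\le3/2$. Write $F_3=F_2(\sqrt f)$. Affine permutations of $\mathbb F_2^3$ are even, so the discriminant of $F_3/F_0$ is a square. Modulo squares this discriminant is $N_{F_2/F_0}(f)$, so $f$ has even valuation. The last break is thus at most 7. As $v>3/2+7/4$, the group $G^v$ fixes $F_3$, a contradiction.

So $c_{pqr}=0$ for $r\ne0$. Since $g$ is group-like and $g-1\in J^3$, the shuffle relations
$$c_{pqr}+c_{qpr}+c_{qrp}=0$$
hold. Adding these relations for $(p,q,r)$ and $(r,q,p)$ gives $c_{pqr}=c_{rqp}$. So only the coefficients $c_{0q0}$ can be non-zero. The relation for $(q,0,0)$ shows that they vanish too. $\square$

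### 5.2. The global consequence

**Proposition 5.2.1.** *If $n\le4$, every continuous $\bar\rho:G_{\mathbb Q}\to\operatorname{GL}_n(\bar{\mathbb F}_2)$ unramified at all odd primes has a 2-group as its image.*

*Proof.* Let $L$ be the compositum of $\mathbb Q(i)$ with the field cut out by $\bar\rho$. Let $d=[L:\mathbb Q]$, and let $\mathcal G$ be the image of $G$ in $\operatorname{Gal}(L/\mathbb Q)$. By Proposition 5.1.2,
$$\frac1d\log|\operatorname{disc}L|=\log2\int_{-1}^\infty\Bigl(1-\frac1{|\mathcal G^t|}\Bigr)dt\le\frac{17}4\Bigl(1-\frac1d\Bigr)\log2<2.9459\Bigl(1-\frac1d\Bigr).$$
The Odlyzko–Poitou inequality for totally imaginary fields [Po] gives
$$\frac1d\log|\operatorname{disc}L|\ge\gamma_{\rm Euler}+\log4\pi-6.860404\,d^{-2/3}>3.1082-6.8605\,d^{-2/3}.$$
For $d\ge280$ the lower bound exceeds $2.947$. For $272\le d<280$ it exceeds $2.944$, while the upper bound is less than $2.936$. So $d<272$.

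Harbater proved [Ha, §2] that a Galois extension of $\mathbb Q$ unramified at all odd primes and of degree $<272$ has degree a power of 2. $\square$

## 6. Proof of the main Theorem

### 6.1. The maximal pro-2 extension

Let $\Pi$ be the Galois group of the maximal pro-2 extension of $\mathbb Q$ unramified at all odd primes. Let $c\in\Pi$ be a complex conjugation.

**Lemma 6.1.1.** *The map $G^0\to\Pi$ is surjective. The image of $H$ lies in the closed normal subgroup generated by $c$.*

*Proof.* A proper closed subgroup of $\Pi$ lies in an open subgroup of index 2. Every quadratic field is ramified at some finite prime, which gives the first assertion.

The only real quadratic field unramified at odd primes is $\mathbb Q(\sqrt2)$. So the quotient of $\Pi$ by the normal closure of $c$ is procyclic. It maps onto $\Gamma\simeq\mathbb Z_2$, and therefore equals $\Gamma$. $\square$

### 6.2. End of the proof

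We first prove c). Put $h=h_2-h_1+1$. Twist each representation by the $(-h_1)$-th or the $(1-h_1)$-th power of the cyclotomic character. This identifies at most two representations with each other, and allows us to assume that the weights lie in $[0,h]$ and that $\rho(c)-1$ has rank $\le2$.

Let $\rho_1,\dots,\rho_s$ be pairwise non-isomorphic representations of this kind. They are defined over a common finite extension of $\mathbb Q_2$, and they factor through $\Pi$. Let $R$ be the $\mathbb Z_2$-algebra spanned by the image of $\rho_1\oplus\dots\oplus\rho_s$. It is free of finite rank over $\mathbb Z_2$. Since $R\otimes\bar{\mathbb Q}_2$ has $s$ non-isomorphic simple modules,
$$s\le\operatorname{rank}_{\mathbb Z_2}R=\dim_{\mathbb F_2}B,\qquad B:=R/2R.$$

Let $\rho:G\to B^\times$ be the natural map. We verify the hypotheses of Theorem 3.3.1.

- Condition (1.0) holds by Lemma 6.1.1.
- Under left multiplication, $R\otimes\mathbb Q_2$ is a subrepresentation of a sum of copies of the $\rho_i$, viewed over $\mathbb Q_2$. So $R$ is a lattice in a semistable representation of $G_K$ with weights in $[0,h]$. By Proposition 4.1, $\rho(G^v)=1$ for $v=v(K,h)$.
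- Let $\xi=c-1\in R$. In each $\rho_i$, the operators $\xi z$ with $z\in R$ preserve the image of $\xi$, which has dimension $\le2$. Hence $\operatorname{St}_4(\xi z_1,\dots,\xi z_4)\xi=0$ in $R$, and so in $B$. By Lemma 6.1.1, $\rho(H)\subset1+B\xi B$. Thus (ii) holds.

Therefore $s\le d(v(K,h))$, which proves c).

In cases a) and b), all composition factors of the reduction have dimension $\le4$. By Proposition 5.2.1 they are trivial, so the image is a pro-2 group. In dimension $\le5$, one of the eigenspaces of complex conjugation has dimension $\le2$. So a) and b) follow from c). $\square$

## 7. Applications

### 7.1. Ramification of bounded depth

**Theorem A.** *Let $\Lambda$ be a complete Noetherian local ring with finite residue field of characteristic 2. Let $\rho:G_{\mathbb Q}\to\operatorname{GL}_n(\Lambda)$ be continuous and unramified at all odd primes. Assume that $n\le4$, or that $n=5$ and the residual representation is not absolutely irreducible. If $\rho(G^v)=1$ for some $v$, then $\rho$ has finite image.*

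*Proof.* We can take $v$ to be an integer $\ge2$. By Proposition 5.2.1, $\rho$ factors through $\Pi$. By Lemma 6.1.1, its image equals $\rho(G^0)$.

Let $R$ be the closed $\mathbb Z_2$-subalgebra of $M_n(\Lambda)$ generated by this image. Every non-zero finite continuous quotient of $R/2R$ satisfies the hypotheses of Theorem 3.3.1, case (i). So the profinite algebra $R/2R$ has dimension $\le d(v)$. By the topological Nakayama lemma, $R$ is a finitely generated $\mathbb Z_2$-module.

The image of $G$ in $(R/R_{\rm tors})^\times$ is the Galois group of a totally ramified 2-adic Lie extension with a trivial ramification subgroup. It is finite by Sen's theorem. The kernel of $R^\times\to(R/R_{\rm tors})^\times$ is also finite. $\square$

### 7.2. Quadratic fields

**Theorem B.** *Let $F$ be $\mathbb Q(i)$, $\mathbb Q(\sqrt2)$ or $\mathbb Q(\sqrt{-2})$, and let $K$ be a finite extension of the completion of $F$ at the prime above 2. Up to isomorphism, there are only finitely many continuous irreducible representations $G_F\to\operatorname{GL}_2(\bar{\mathbb Q}_2)$ which are unramified outside 2 and semistable over $K$ with Hodge–Tate weights in a given bounded interval.*

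*Proof.* We can assume that $K/\mathbb Q_2$ is Galois. The induction of such a representation to $G_{\mathbb Q}$ has dimension 4. It is unramified at odd primes and semistable over $K$, with weights in the same interval. By part a) of the main Theorem, its irreducible constituents belong to a fixed finite set. The original representation is a constituent of the restriction to $G_F$ of one of them. $\square$
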